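\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{qst}{Question}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{$(\roman{enumi})$}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Or}{\mathrm{O}}
\newcommand{\Ha}{\mathcal{H}}
\newcommand{\RCD}{\mathrm{RCD}}
\newcommand{\CAT}{\mathrm{CAT}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\reg}{\mathrm{reg}}
\DeclareMathOperator{\rot}{rot}
\DeclareMathOperator{\disp}{disp}

\title{Recognizing orbifolds by their metric}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We characterize Riemannian orbifolds among Alexandrov spaces and noncollapsed $\RCD$ spaces by an upper curvature bound at regular points and a condition on cone angles in codimension two. As an application, we show that every noncollapsed limit of Einstein $n$-manifolds is a real analytic orbifold outside a closed set of topological dimension at most $n-5$.
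\end{abstract}

\maketitle

\section{Introduction}

A Riemannian orbifold is determined by its distance function. Following a suggestion of Lytchak, Lange \cite{La} defines it as a length space that is locally isometric to finite quotients of Riemannian manifolds, and he shows that orbifold coverings can be described metrically as well. This definition presupposes the local models. For a space that arises as a limit or as a completion one usually knows only some curvature bounds, and one would like to deduce that the models exist. For manifolds this is achieved by the theorem of Berestovskij and Nikolaev \cite{BN}. We prove a corresponding theorem for orbifolds and apply it to the singularities of limits of Einstein manifolds.

A \emph{manifold of bounded curvature} is a topological manifold with a length metric whose curvature is bounded from below and from above in the local sense of Alexandrov. By \cite{BN} such a metric is Riemannian of class $C^{1,\alpha}$.

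\begin{dfn}\label{dfn:orbifold}
A point of a length space is an \emph{orbifold point} if it has a neighborhood isometric to $M/G$, where $M$ is a manifold of bounded curvature and $G$ is a finite group of isometries of $M$. We call $M$ a \emph{chart}. The orbifold point is \emph{smooth} if $M$ can be chosen to be a smooth Riemannian manifold.
\end{dfn}

Neighborhoods carry their induced length metrics here. The Riemannian orbifolds of \cite{La} are the spaces all of whose points are smooth orbifold points.

By a \emph{noncollapsed space} of dimension $n\geq 2$ we mean a metric space that is $\RCD(K,n)$ for some $K$ with respect to the Hausdorff measure $\Ha^n$ \cite{DG}. Examples are $n$-dimensional Alexandrov spaces \cite{Pet,ZZ} and noncollapsed limits of manifolds with a lower Ricci curvature bound. A point is \emph{regular} if $\R^n$ is a tangent cone at it, and \emph{singular} otherwise. The space \emph{has no boundary} if no tangent cone is a half-space.

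\begin{thm}\label{thm:main}
Let $X$ be an $n$-dimensional noncollapsed space without boundary, let $U\subset X$ be open and let $\kappa\in\R$. The following are equivalent.
\begin{enumerate}
\item Every point of $U$ is an orbifold point with a chart of curvature $\leq\kappa$.
\item Every regular point of $U$ has a $\CAT(\kappa)$ neighborhood, and whenever a tangent cone at a point of $U$ has the form $\R^{n-2}\times C$, the angle of the cone $C$ is $2\pi/m$ for an integer $m$.
\end{enumerate}
In this case a point of $U$ is a smooth orbifold point if and only if near it the regular set is smooth and each covariant derivative of its curvature tensor is bounded.
\end{thm}

Condition $(ii)$ contains no assumption on the structure of the singular set, on the local topology, or on the singularities of codimension greater than two. Boundaries are treated by means of the metric double $2X$ along $\partial X$, where we set $2X=X$ if $\partial X=\emptyset$.

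\begin{cor}\label{cor:alex}
An Alexandrov space $X$ of finite dimension $n\geq2$ consists of orbifold points if and only if each point of $2X$ has a neighborhood that satisfies condition $(ii)$ of Theorem \ref{thm:main} for some $\kappa$.
\end{cor}

Flat two-dimensional cones show that the angle condition is needed. Cones over round spheres of dimension at least two and radius less than one show that $\kappa$ has to be uniform, and a Euclidean ball shows that one has to pass to the double. For orbit spaces of isometric group actions, Lytchak and Thorbergsson \cite{LT} proved that orbifold points are detected by the boundedness of the curvature; see \cite{NT} for related results on collapsed limits with bounded curvature. In those settings a smooth manifold that maps onto the space is available from the start.

The proof of Theorem \ref{thm:main} examines a point that is generic, in the sense of Baire, in the set of non-orbifold points. Using Lange's theorem on discrete submetries we show that all blow-ups at such a point are flat orbifolds. We deduce that the holonomy of a short loop in the regular set is either far from the identity or quadratically small in the length, however close the loop comes to the singular set. This dichotomy defines a finite covering of the regular set, and its completion is the chart.

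\subsection{Applications}

An \emph{Einstein limit} is a pointed Gromov--Hausdorff limit of complete Einstein $n$-manifolds $(M_i,p_i)$ with bounded Einstein constants and with the volumes of the balls $B_1(p_i)$ bounded away from zero. Its regular set is a smooth Einstein manifold \cite{An90,CC}, and its singular set $S$ has codimension at least four by the theorem of Cheeger and Naber \cite{CN}. For $n=4$ the limit is an orbifold \cite{An89,BKN,Ti,CN}. In higher dimensions it is expected to be an orbifold outside a set of codimension five, cf.\ \cite{CT,Na,HO}. Jiang and Naber \cite{JN} showed that $S$ is rectifiable and that the tangent cone is a flat orbifold at $\Ha^{n-4}$-almost every point of $S$. For $n=5$, Huang and Ozuch \cite{HO} showed, among other things, that the limit is an orbifold along the interior of singular geodesics. We prove the expected statement in all dimensions, with codimension understood topologically.

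\begin{thm}\label{thm:einstein}
An Einstein limit of dimension $n\geq5$ is a real analytic Einstein orbifold outside a closed set of topological dimension at most $n-5$.
\end{thm}

We do not obtain the same bound for the Hausdorff dimension, see Question \ref{qst:hausdorff}. The proof uses the following removability theorem. It extends the theorem on isolated singularities in \cite{An89,BKN,Ti} to arbitrary singular sets, and may be compared with the theorem of Tao and Tian on Yang--Mills connections \cite{TT}. We write $\Theta(x)=\lim_{r\to0}\Ha^n(B_r(x))/(\omega_nr^n)$ for the volume density.

\begin{thm}\label{thm:removable}
Let $x$ be a singular point of an Einstein limit of dimension $n\geq4$. There is $\varepsilon=\varepsilon(n,\Theta(x))>0$ for which the following are equivalent.
\begin{enumerate}
\item $x$ is an orbifold point with a real analytic Einstein chart.
\item $d(y,S)^2|\Rm|(y)\leq\varepsilon$ for all regular points $y$ in a neighborhood of $x$.
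\item $|\Rm|^{n/2}$ is integrable over the regular part of a neighborhood of $x$.
\end{enumerate}
\end{thm}

\subsection{Structure of the paper}

Section \ref{sec:basics} collects the results that we use. Theorem \ref{thm:main} is proved in three steps: we determine blow-ups in Section \ref{sec:blowup}, estimate holonomies in Section \ref{sec:holonomy} and construct charts in Section \ref{sec:charts}. Theorems \ref{thm:removable} and \ref{thm:einstein} are proved in Section \ref{sec:einstein}.

\section{Basics on spaces with curvature bounds}\label{sec:basics}

We denote closed balls by $B_r(x)$. All paths are Lipschitz, and $\gamma\sigma$ is the path $\gamma$ followed by $\sigma$.

\subsection{Manifolds of bounded curvature}\label{sub:bounded}

Let $M$ be a manifold with curvature between $k$ and $\kappa$. In harmonic coordinates its metric is of class $W^{2,p}$ for all $p<\infty$. On relatively compact subsets it is a $C^1$ limit of smooth metrics whose curvature bounds tend to $k$ and $\kappa$, and its geodesics are determined by their initial vectors \cite{BN,KL}. Hence the following facts carry over from the smooth case. The geodesic flow preserves the Liouville measure. The local Cheeger--Gromov compactness theorem holds under a lower volume bound. Finally, let $d_c$ be the metric of constant curvature $c$ in normal coordinates on a ball in $T_pM$, with radius small in terms of $\kappa$. By Rauch's theorem, on the open star-shaped part of this ball where it is defined, $\exp_p$ is a local homeomorphism that is locally $1$-Lipschitz with respect to $d_k$, and whose local inverses are $1$-Lipschitz with respect to $d_\kappa$.

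\subsection{Affine holonomy}

For a path $\gamma$ in $M$ from $a$ to $b$ let $P_\gamma$ be the parallel transport, and let $v_\gamma\in T_aM$ be the endpoint of the development of $\gamma$. The \emph{affine transport} $A_\gamma(v)=P_\gamma(v-v_\gamma)$ is an isometry $T_aM\to T_bM$, and $A_{\gamma\sigma}=A_\sigma A_\gamma$. The \emph{displacement} $\disp(\gamma)=|v_\gamma|$ is at most the length of $\gamma$. For a loop $\gamma$ and $r>0$ we set
\[
\rot(\gamma)=\|P_\gamma-\mathrm{id}\|,\qquad |\gamma|_r=\rot(\gamma)+\frac{\disp(\gamma)}{100\,r}.
\]
Both $\rot$ and $\disp$ are subadditive on loops and invariant under reversal. If $\tau$ is a path of length $\ell$, then
\begin{equation}\label{eq:conj}
\rot(\tau\gamma\tau^{-1})=\rot(\gamma),\qquad \disp(\tau\gamma\tau^{-1})\leq\disp(\gamma)+\ell\rot(\gamma).
\end{equation}
The curvature of the affine connection consists of the Riemann tensor and the vanishing torsion. So the usual estimate of holonomy by curvature gives, for $r\leq1$,
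\begin{equation}\label{eq:disc}
|\gamma|_r\leq C(n,k,\kappa,L)\,r^2
\end{equation}
whenever $\gamma$ bounds an $Lr$-Lipschitz map of the unit disc into $M$, cf.\ \cite{BK}. A free homotopy between two loops is treated by cutting the annulus and applying \eqref{eq:disc} and \eqref{eq:conj}.

\subsection{Noncollapsed spaces}\label{sub:rcd}

Let $X$ be a noncollapsed space without boundary. A \emph{blow-up at $x\in X$} is a pointed Gromov--Hausdorff limit $(Y,y)$ of a sequence $(X,d/r_i,x_i)$ with $r_i\to0$ and $x_i\to x$. Tangent cones are the blow-ups with $x_i=x$. We use the following results.

\begin{itemize}
\item Every such sequence subconverges. The limit is a noncollapsed $\RCD(0,n)$ space, volumes of balls converge, and $\Theta$ is lower semicontinuous under the convergence. A point is regular if and only if $\Theta=1$ there \cite{DG}. By the Bishop--Gromov inequality, the asymptotic volume ratio of a blow-up at $x$ is at least $\Theta(x)$.
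\item Tangent cones are metric cones \cite{DG}. By the splitting theorem each has the form $\R^j\times C(Z)$, where $\R^j\times\{o\}$ is the set of all its tips. If $j\leq n-2$, then $Z$ is a compact connected $\RCD$ space of dimension $n-j-1$ \cite{Ke}.
\item The singular set of $X$ has Hausdorff dimension at most $n-2$ \cite{DG}, and blow-ups have no boundary \cite{BNS}.
\item If $A\subset X$ is closed and $\Ha^{n-1}(A)=0$, then each point of $X\setminus A$ is joined to almost every other one by a shortest path in $X\setminus A$ \cite[Appendix A]{KM}.
\end{itemize}

The next lemma is a Baire category version of Preiss's principle that tangents of tangents are tangents \cite{Pr}.

\begin{lem}\label{lem:generic}
Every nonempty closed set $A\subset X$ contains a dense set of points $x$ with the following property. Each blow-up $(Y,y)$ at $x$ with base points $x_i\in A$ is a tangent cone at $x$, and each point of $Y$ that is a limit of points of $A$ is a tip of $Y$ with density $\Theta(x)$.
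\end{lem}

We call these points \emph{generic in $A$}.

\begin{proof}
Let $(V_a)$ be a countable base of the pointed Gromov--Hausdorff topology on proper length spaces. The set $O_{a,j}$ of all $z\in A$ with $(X,d/r,z)\in V_a$ for some $r<1/j$ is open in $A$. By Baire's theorem, the points $x$ that lie in none of the boundaries $\partial O_{a,j}$ are dense in $A$. If $(Y,y)\in V_a$ is a blow-up at such a point with $x_i\in A$, then $x$ lies in the closure of $O_{a,j}$, hence in $O_{a,j}$, for every $j$. So $(Y,y)$ is a tangent cone at $x$. If $z\in Y$ is a limit of points of $A$, the same applies to $(Y,z)$.
\end{proof}

\section{Blow-ups at generic points}\label{sec:blowup}

Until the end of the proof of Proposition \ref{prp:chart}, $X$ is a noncollapsed $\RCD(K,n)$ space without boundary and $U$ satisfies condition $(ii)$ of Theorem \ref{thm:main}. We write $R$ and $S$ for the regular and the singular part of $U$, and we set $k=K-(n-2)\kappa$.

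\begin{lem}\label{lem:regular}
The set $R$ is open and is a manifold with curvature between $k$ and $\kappa$. Near every point of $U$ the induced length metric of $R$ agrees with $d$.
\end{lem}
\begin{proof}
A small closed ball about a regular point is convex and $\CAT(\kappa)$, so it satisfies $\mathrm{CD}(K,n)$ with respect to $\Ha^n$. By the theorem of Kapovitch and Ketterer \cite{KK}, such a space is an Alexandrov space of curvature $\geq k$. A regular point of an Alexandrov space has a manifold neighborhood, and by \cite{BN} all points of this neighborhood are regular. The last claim follows from the last item in Section \ref{sub:rcd}, applied to the part of $S$ in a closed ball.
\end{proof}

Let $N\subset U$ be the set of points that are not orbifold points with a chart of curvature between $k$ and $\kappa$. It is closed in $U$ and contained in $S$. We want to show that it is empty. The following is a form of Fukaya's compactness theorem for orbifolds \cite{Fu}.

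\begin{lem}\label{lem:flat}
Let $Y$ be a blow-up at a point of $U$, and let $z\in Y$ be a limit of points $z_i$ with $\liminf d(z_i,N)/r_i>0$. Then $Y$ is a flat orbifold near $z$.
\end{lem}
\begin{proof}
We use the rescaled metrics, in which $B_{2s}(z_i)$ misses $N$ for some $s>0$. Continuing geodesics through the charts defines exponential maps $E_i$ from $B_s(0)\subset\R^n$ to $X$ with $E_i(0)=z_i$. The curvature bounds tend to zero. By Rauch's theorem, $E_i$ is therefore locally the composition of a $(1+o(1))$-bi-Lipschitz homeomorphism onto an open subset of a chart with the projection of that chart. In particular paths can be lifted with almost the same length. A subsequence converges to a map $E:B_s(0)\to Y$ with $E(B_t(v))=B_t(E(v))$ for $|v|+t<s$. The fibers of $E$ are limits of fibers of the $E_i$.

By the area formula and the lower volume bound, some regular point $y_i\in B_{s/10}(z_i)$ has at most $C$ preimages in $B_{s/2}(0)$, with $C$ independent of $i$. Any $y'\in B_{s/10}(z_i)$ can be joined to $y_i$ by a path of length at most $s/4$ that lies in $R$ except for its initial point. As $E_i$ is a local homeomorphism over $R$, lifts of this path with distinct initial points have distinct endpoints. So $y'$ has at most $C$ preimages in $B_{s/10}(0)$, and the fibers of $E$ are finite near $0$.

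Choose $t<s/200$ so that $0$ is the only preimage of $z$ in $B_{10t}(0)$. Then $E$ restricts to a submetry with finite fibers between the open $t$-balls about $0$ and $z$. By \cite[Theorem 1.2]{La}, a submetry with discrete fibers from a Riemannian orbifold is a covering of Riemannian orbifolds. The claim follows.
\end{proof}

\begin{dfn}
A point $x\in U$ is \emph{tame} if every blow-up $Y$ at $x$ is isometric to $\R^n/H$ for a finite group $H<\Or(n)$, and every point of $Y$ that is a limit of points of $S$ is singular.
\end{dfn}

Here the base point of $Y$ may be any point of $\R^n/H$. By Section \ref{sub:rcd}, the group $H$ contains no reflections and has order at most $1/\Theta(x)$.

\begin{prp}\label{prp:tame}
The points of $U\setminus N$ and the generic points of $N$ are tame. In particular, tame points are dense in $S$.
\end{prp}
\begin{proof}
Let $x$ be such a point and let $Y$ be a blow-up at $x$. Suppose first that $d(x_i,N)/r_i\to\infty$ along a subsequence. Then $Y$ is a complete flat orbifold by Lemma \ref{lem:flat}. Complete orbifolds of constant curvature and dimension at least two are quotients of the simply connected space forms \cite[Chapter III.$\mathcal G$]{BH}. So $Y=\R^n/H$, and $H$ is finite because $Y$ has Euclidean volume growth.

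Otherwise $x$ is generic in $N$, and after moving the base points we have $x_i\in N$. By Lemma \ref{lem:generic}, $Y=\R^j\times C(Z)$ is a tangent cone at $x$, and all limits of points of $N$ lie in $\R^j\times\{o\}$. Since $x$ is singular and $Y$ has no boundary, we have $j\leq n-2$. If $j=n-2$, then $Z$ is a circle and the angle condition gives $Y=\R^n/\Z_m$. If $j\leq n-3$, then $Y$ is a flat orbifold away from $\R^j\times\{o\}$ by Lemma \ref{lem:flat}. In its flat charts the coordinates of $\R^j$ are affine and the squared distance to a tip has the form $|v-v_0|^2$. Hence $Z$ is a compact orbifold of curvature $1$ and dimension at least two. So it is a finite quotient of the unit sphere, and again $Y=\R^n/H$.

Finally, a singular orbifold point has density at most $1/2$, and so has every limit of such points. A limit of points of $N$ has density $\Theta(x)<1$.
\end{proof}

\section{Holonomy of short loops}\label{sec:holonomy}

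Fix a tame point $x\in S$. We say that a statement holds \emph{at small scales} if there is $r_0>0$ such that it holds for all $r\leq r_0$ and all points and paths starting in $B_{r_0}(x)$. Constants do not depend on $r$. To prove such a statement \emph{by blow-up} means to take a sequence of counterexamples and to pass to a blow-up at $x$.

Let $Y=\R^n/H$ be a blow-up at $x$ with regular set $Y_\reg$. On balls that stay away from $S$, the Cheeger--Gromov theorem shows that the convergence is $C^1$ and that the limit is a flat manifold. Together with tameness this has two consequences. First, $S$ converges to the singular set of $Y$. Second, on a neighborhood of any compact subset of $Y_\reg$ there are embeddings $\phi_i$ into $R$, compatible with the convergence, such that $r_i^{-2}\phi_i^*g$ tends to the flat metric in $C^1$. The rescaled affine transports along the images of paths of bounded length then converge to those of $Y_\reg$.

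\subsection{Loops far from the singular set}

\begin{lem}\label{lem:thick}
Let $Y=\R^n/H$ be a blow-up at $x$, let $Q\subset Y_\reg$ be compact and let $L>0$. There is $C$ such that, for large $i$, we have $|\phi_i\circ c|_{r_i}\leq Cr_i^2$ for every loop $c$ in $Q$ of length at most $L$ whose lift to $\R^n$ is closed.
\end{lem}
\begin{proof}
Each of these loops is uniformly close to one of finitely many of them. By \eqref{eq:conj} and \eqref{eq:disc} it suffices to treat a single loop, and we may change it by a homotopy in $Y_\reg$. Its lift lies in the complement of finitely many subspaces of codimension at least two. The fundamental group of this complement is normally generated by small circles around generic points of the subspaces of codimension two. Near the image $z$ of such a point, $Y$ is isometric to a neighborhood of $0$ in
\[
W=\R^{n-2}\times(\R^2/\Z_m),\qquad m\geq2.
\]
So we can assume that $c$ runs $m$ times around the axis of $W$ near $z$.

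We need the following rigidity property. There is $\varepsilon>0$ such that, if $|H'|\leq2/\Theta(x)$, if $y\in\R^n/H'$ is singular and if $B_{100}(y)$ is $2\varepsilon$-close to $B_{100}(0)\subset W$ as a pointed space, then $B_{10}(y)$ is isometric to $B_{10}(0)$. To see this, take a sequence $(H_j,y_j)$ with $\varepsilon_j\to0$, and conjugate $H_j$ by a translation so that $y_j$ is the image of the origin. As the orders are bounded, the groups are uniformly discrete. After passing to a subsequence, each of their elements converges or tends to infinity. In the limit group the stabilizer of the origin is the rotation group $\Z_m$. Comparing volumes shows that all its other elements move the origin by at least $200$. So for large $j$ the elements of $H_j$ that move the origin by at most $100$ are the $m$ rotations about some affine subspace of codimension two. This subspace contains the origin because $y_j$ is singular, and the property follows.

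Call $(q,r)$ a \emph{neck} if $q\in S$ and $B_{100r}(q)$ is $\varepsilon r$-close to $B_{100r}(0)\subset W$. By blow-up and rigidity, for every neck at small scales the rescaled ball $B_{10r}(q)$ is as close to $B_{10}(0)\subset W$ as we wish. In particular $(q,r/10)$ is again a neck. Moreover, the part of $B_5(0)$ at distance at least $1/100$ from the axis embeds almost isometrically into $(R,d/r)$. Let $\mu(q,r)$ be the image of the loop that runs $m$ times around the axis at distance $1$ from $0$. Up to orientation, $\mu(q,r/10)$ is uniformly close to the image of the corresponding loop at distance $1/10$. Hence the two loops $\mu(q,r)$ and $\mu(q,r/10)$ are joined by a $Cr$-Lipschitz homotopy in $R$.

By Proposition \ref{prp:tame} there are tame points $q_i\in S$ converging to $z$. For a small fixed $s>0$ and large $i$, the pair $(q_i,sr_i)$ is a neck. Fix such an $i$ and put $t_j=10^{-j}sr_i$ and $\mu_j=\mu(q_i,t_j)$. By \eqref{eq:conj} and \eqref{eq:disc},
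\begin{align*}
\rot(\mu_j)&\leq\rot(\mu_{j+1})+Ct_j^2,\\
\disp(\mu_j)&\leq\disp(\mu_{j+1})+Ct_j\rot(\mu_{j+1})+Ct_j^3,
\end{align*}
with $C$ independent of $i$ and $j$. Since $q_i$ is tame, every tangent cone at $q_i$ along a subsequence of $(t_j)$ is a finite quotient of $\R^n$, and by rigidity it is $W$. The limit of the loops $\mu_j$ has trivial holonomy in $W$, so $\rot(\mu_j)\to0$. Also $\disp(\mu_j)\to0$, because the lengths tend to zero. Summing the first inequality gives $\rot(\mu_j)\leq C't_j^2$, and summing the second one then gives $\disp(\mu_j)\leq C't_j^3$. As $\phi_i\circ c$ is joined to $\mu_0^{\pm1}$ by a $Cr_i$-Lipschitz homotopy in $R$, the lemma follows.
\end{proof}

\subsection{Arbitrary paths}

Call a path \emph{$(L,r)$-thick} if its length is at most $Lr$ and its distance from $S$ is at least $r/L$. By blow-up there is $\delta\in(0,1)$ such that at small scales each ball of radius $r$ contains a point at distance at least $\delta r$ from $S$. We call such points \emph{$r$-deep}.

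Consider a union of at most $1/\Theta(x)$ affine subspaces of codimension at least two in $\R^n$, and two points at distance $a\leq21$ from each other and at least $\delta/4$ from this union. By compactness there is a uniform $L\geq30$ such that these points are joined by a path of length at most $a+1$ at distance at least $2/L$ from the union. By blow-up we obtain the following two statements at small scales.
\begin{itemize}
\item[(T1)] Two $r/2$-deep points at distance at most $2r$ are joined by an $(L,r)$-thick path of length at most $4r$.
\item[(T2)] There is $C_0$ such that for each $(4L,r)$-thick path $\gamma$ with $r$-deep endpoints and $\disp(\gamma)\leq20r$ there is an $(L,r)$-thick path $\sigma$ with the same endpoints and $|\gamma\sigma^{-1}|_r\leq C_0r^2$.
\end{itemize}
Indeed, suppose that (T2) fails for paths $\gamma_i$ and constants tending to infinity. Lift $\phi_i^{-1}\circ\gamma_i$ to $\R^n$, join the ends of the lift as above, and apply Lemma \ref{lem:thick} to the resulting loop. This gives a contradiction.

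\begin{lem}\label{lem:replace}
At small scales, for each path $\gamma$ in $R$ of length at most $r$ there are paths $\tau,\tau'$ in $R$ of length at most $8r$ and an $(L,r)$-thick path $\sigma$ such that
\[
|\tau\gamma\tau'^{-1}\sigma^{-1}|_r\leq4C_0r^2.
\]
If $\gamma$ is closed, we can take $\tau=\tau'$. If the ends of $\gamma$ have distance at least $\eta r$ from $S$, we can take $\tau$ and $\tau'$ to be $(L(\eta),r)$-thick.
\end{lem}
\begin{proof}
Let $\gamma:[0,r]\to R$ be $1$-Lipschitz and put $s_j=2^{-j}r$. For each $t\in s_j\Z\cap[0,r]$ choose an $s_j$-deep point $p_j(t)\in B_{s_j}(\gamma(t))$, taking $\gamma(t)$ itself whenever possible. Join $p_j(t)$ to $p_{j+1}(t)$ by a path $c_j(t)$ as in (T1) with $r=s_j$, constant if the two points agree. Fix $J$ such that $\gamma$ has distance at least $s_J$ from $S$. The path $\tau_j(t)=c_j(t)\cdots c_{J-1}(t)$ runs from $p_j(t)$ to $\gamma(t)$ and has length at most $8s_j$. For a dyadic interval $I=[t,t+s_j]$ the path
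\[
\gamma_I=\tau_j(t)\,\gamma|_I\,\tau_j(t+s_j)^{-1}
\]
has length at most $17s_j$.

We show by descending induction on $j$ that $|\gamma_I\sigma_I^{-1}|_{s_j}\leq4C_0s_j^2$ for some $(L,s_j)$-thick path $\sigma_I$. For $j=J$ take $\sigma_I=\gamma|_I$. For $j<J$ let $I'$ and $I''$ be the halves of $I$. Up to backtracking, $\gamma_I$ equals $c_j(t)\gamma_{I'}\gamma_{I''}c_j(t+s_j)^{-1}$. The path
\[
\beta=c_j(t)\,\sigma_{I'}\sigma_{I''}\,c_j(t+s_j)^{-1}
\]
is $(4L,s_j)$-thick. The loop $\gamma_I\beta^{-1}$ is a product of conjugates of $\gamma_{I'}\sigma_{I'}^{-1}$ and $\gamma_{I''}\sigma_{I''}^{-1}$ by paths of length at most $13s_j$. By \eqref{eq:conj}, such a conjugation multiplies $|\cdot|_{s_j}$ by at most $3/2$. Since $|\cdot|_{s_j}\leq|\cdot|_{s_{j+1}}$, we get
\[
|\gamma_I\beta^{-1}|_{s_j}\leq2\cdot\tfrac32\cdot4C_0s_{j+1}^2=3C_0s_j^2.
\]
In particular $\disp(\beta)\leq17s_j+300C_0s_j^3\leq20s_j$. Applying (T2) to $\beta$ completes the induction. The case $j=0$ is the lemma, and the two supplements follow from the choice of the $p_j(t)$ and $c_j(t)$ for $t=0,r$.
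\end{proof}

\begin{prp}\label{prp:gap}
There is $C$ such that the following statements hold.
\begin{enumerate}
\item At small scales, each loop $\gamma$ in $R$ of length at most $r$ satisfies $|\gamma|_r\leq Cr^2$ or $\rot(\gamma)\geq\Theta(x)$.
\item Let $\eta>0$. At small scales, for each path $\gamma$ in $R$ of length at most $r$ there is a path $\sigma$ in $R$ with the same endpoints, of length at most $\disp(\gamma)+\eta r$, such that $\rot(\gamma\sigma^{-1})<\Theta(x)$.
\item Let $s>0$. There are arbitrarily small $\rho>0$ and points $o\in R\cap B_{2s\rho}(x)$ such that each loop in $R$ at $o$ of length at most $\rho$ has displacement at most $3s\rho$.
\end{enumerate}
\end{prp}
\begin{proof}
$(i)$ By Lemma \ref{lem:replace} and \eqref{eq:conj} it suffices to show that an $(L,r)$-thick loop satisfies $|\gamma|_r\leq Cr^2$ or $\rot(\gamma)\geq2\Theta(x)$. We argue by blow-up. If the limit loop has a closed lift to $\R^n$, then Lemma \ref{lem:thick} applies. Otherwise $\rot$ converges to $\|h-\mathrm{id}\|$ for some nontrivial $h\in H$, and this is at least $2\sin(\pi/|H|)\geq4\Theta(x)$.

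$(ii)$ We again argue by blow-up. By Lemma \ref{lem:regular} we can extend both ends of $\gamma_i$ within $R$, by paths of length at most $\eta r_i/10$, to $\eta r_i/20$-deep points. By Lemma \ref{lem:replace}, the rescaled transport along the extended paths converges to the transport along a path in $Y_\reg$ between the limits of these points. The ends of a lift of this path have distance at most $\lim\disp(\gamma_i)/r_i+\eta/5$. Join them by an almost straight path that avoids the singular subspaces, transfer it to $R$ by $\phi_i$, and attach the two extensions. The resulting paths $\sigma_i$ have the required length, and $\rot(\gamma_i\sigma_i^{-1})\to0$.

$(iii)$ Take a tangent cone $\R^n/H$ at $x$ along scales $\rho_i$, and let $o_i$ converge to a regular point at distance $s$ from the base point. The base point is a tip, so its lift is fixed by $H$. By Lemma \ref{lem:replace}, the rescaled displacements of loops at $o_i$ of length at most $\rho_i$ subconverge to distances between two lifts of $\lim o_i$. These are at most $2s$.
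\end{proof}

\section{Construction of orbifold charts}\label{sec:charts}

We compare short paths by their holonomy, as in Gromov's work on almost flat manifolds \cite{BK}. First we note that geodesics rarely meet $S$.

\begin{lem}\label{lem:complete}
Let $x\in S$ be tame and let $\rho$ be small. For almost every $p\in R\cap B_\rho(x)$, almost every unit speed geodesic from $p$ exists in $R$ up to time $\rho$.
\end{lem}
\begin{proof}
By blow-up there is $C$ such that, for each $\eta\in(0,1)$ and at small scales, $S\cap B_r(y)$ is covered by $C\eta^{2-n}$ balls of radius $\eta r$. Fix $\eta\leq1/2$ with $C\eta^{1/2}\leq1$ and iterate. It follows that the $t$-neighborhood of $S\cap B_{3\rho}(x)$ has volume $O(t^{3/2})$. A geodesic that ceases to exist before time $\rho$ tends to a point of $S$, so it lies in this neighborhood at one of the times $0,t/2,t,\ldots$ before $\rho$. By Liouville's theorem, the initial vectors of these geodesics have measure $O(t^{1/2})$ for every small $t$.
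\end{proof}

\begin{prp}\label{prp:chart}
No tame point belongs to $N$.
\end{prp}
\begin{proof}
Let $x\in S$ be tame. Put $s=10^{-5}$ and choose $o$ and a small $\rho$ as in Proposition \ref{prp:gap}, $(iii)$.

\emph{The covering.} Call two paths $\alpha,\beta$ in $R$ near $x$, with the same endpoints and of length at most $\rho$, \emph{equivalent} if $\rot(\alpha\beta^{-1})<\Theta(x)$. By Proposition \ref{prp:gap}, $(i)$, this implies $\rot(\alpha\beta^{-1})<\Theta(x)/10$. So we have an equivalence relation, and it is compatible with concatenation as long as the lengths remain at most $\rho$. By parts $(iii)$ and $(ii)$, each class of loops at $o$ contains a loop of length at most $4s\rho$. Hence these classes form a group $G$. It is finite, because the parallel transports of inequivalent loops are $\Theta(x)$-separated.

Let $R_0$ be the component of $o$ in $\{y\in R: d(x,y)<\rho/10\}$. Let $\tilde R$ be the set of classes of paths in $R$ of length at most $\rho/2$ that run from $o$ to a point of $R_0$. The classes with a given endpoint form a free $G$-orbit, and each has a representative of length at most $\rho/4$ by Lemma \ref{lem:regular}. Appending paths in small convex balls gives $\tilde R\to R_0$ the structure of a connected covering with deck transformation group $G$. A loop in $R_0$ of length at most $\rho/5$ has closed lifts if and only if it is equivalent to the constant loop.

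Let $M$ be the completion of $\tilde R$ with respect to the lifted length metric. The group $G$ acts isometrically on $M$, and by Lemma \ref{lem:regular} the quotient $M/G$ agrees with $X$ near $x$. Let $\tilde o$ be a lift of $o$. All preimages of $x$ lie in $B_{10s\rho}(\tilde o)$. Put $\rho'=\rho/100$. By Proposition \ref{prp:gap}, paths $\gamma$ in $\tilde R$ that start in $B_{2\rho'}(\tilde o)$ and have length at most $r$ satisfy
\begin{align}
|\gamma|_r&\leq Cr^2&&\text{if $\gamma$ is closed and $r\leq20\rho'$},\label{eq:closed}\\
d(a,b)&\leq\disp(\gamma)+r/10&&\text{if $\gamma$ joins $a$ to $b$ and $r\leq4\rho'$}.\label{eq:open}
\end{align}
It remains to show that $M$ is a manifold with curvature between $k$ and $\kappa$ near $B_{10s\rho}(\tilde o)$.

\emph{The exponential map.} By Lemma \ref{lem:complete}, for a dense set of points $p\in\tilde R\cap B_{\rho'}(\tilde o)$ the map $E=\exp_p$ is defined on a relatively open star-shaped subset $\Omega$ of full measure in $B_{\rho'}(0)\subset T_p\tilde R$. We claim that
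\begin{equation}\label{eq:bilip}
\tfrac12|v-w|\leq d(E(v),E(w))\leq2|v-w|\qquad\text{for }v,w\in\Omega.
\end{equation}
Let $v\neq w$ and let $D\in(0,2\rho']$ be the maximum of $d(E(tv),E(tw))$ over $t\in[0,1]$. Fix $t$, and let $\sigma$ be a path in $\tilde R$ from $E(tv)$ to $E(tw)$ of length at most $2D$. The two radial geodesics and $\sigma$ form a loop at $p$. Insert further cross paths of length at most $2D$ at parameter intervals $D/\rho'$. This writes the loop as a product of at most $3\rho'/D$ loops of length at most $6D$, conjugated by paths of length at most $\rho'$. By \eqref{eq:closed} and \eqref{eq:conj}, its affine holonomy moves each point of $B_{\rho'}(0)$ by at most $C\rho^2D$. Evaluating it at $tv$ yields, for small $\rho$,
\[
\big|\disp(\sigma)-t|v-w|\big|\leq C\rho^2D\leq D/10.
\]
If $t$ realizes the maximum, then \eqref{eq:open} gives $D\leq|v-w|+3D/10$, so $D\leq2|v-w|$. For $t=1$ we find that every such $\sigma$ has length at least $|v-w|-D/10$. This proves \eqref{eq:bilip}.

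Thus $E$ extends to a bi-Lipschitz embedding of $B_{\rho'}(0)$ into $M$. Along a path in $\tilde R$ from $p$ of length less than $\rho'/2$, the set of times at which the path lies in the image is closed. It is also open, by \eqref{eq:bilip} and invariance of domain. Hence the image contains the open ball of radius $\rho'/2$ about $p$. In particular, this ball is a topological manifold.

\emph{The curvature bounds.} By Rauch's theorem, $E$ is locally $1$-Lipschitz on $\Omega$ with respect to $d_k$, and $E^{-1}$ is locally $1$-Lipschitz on $E(\Omega)$ with respect to $d_\kappa$. Both maps are Lipschitz and both sets have full measure. So the bounds hold on all of $B_{\rho'}(0)$ and on the part of the manifold $\tilde R$ in the image, respectively. As $M$ is the completion of the length space $\tilde R$, we obtain
\begin{equation}\label{eq:hinge}
d_\kappa(v,w)\leq d(E(v),E(w))\leq d_k(v,w)\qquad\text{for }|v|,|w|\leq\rho'/10.
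\end{equation}
By the Arzel\`a--Ascoli theorem, for every $p\in B_{\rho'/2}(\tilde o)$ there is a map $E$ from $B_{\rho'/10}(0)$ onto $B_{\rho'/10}(p)$ that satisfies $E(0)=p$ and \eqref{eq:hinge}.

Given three points $E(u),E(v),E(w)$ near $p$, the three $k$-comparison angles at $p$ are at most the Euclidean angles between $u,v,w$. Their sum is thus at most $2\pi$, and $M$ has curvature $\geq k$ near $p$. If $p$ lies in the interior of a shortest path from $E(v)$ to $E(w)$, then the second inequality in \eqref{eq:hinge} forces $v$ and $w$ to point in opposite directions. By the first inequality, the $\kappa$-comparison angles at $p$ between $E(u)$ and these two points sum to at least $\pi$. By Alexandrov's lemma this is the $\CAT(\kappa)$ inequality for the distance from $E(u)$ to $p$. Hence a component of the preimage of a small ball about $x$, with its stabilizer in $G$, is the required chart.
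\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Assume $(ii)$. If $N$ were nonempty, it would contain a generic point. This point would be tame by Proposition \ref{prp:tame}, contradicting Proposition \ref{prp:chart}. So $(i)$ holds.

Conversely, the tangent cone at an orbifold point is $\R^n/G_x$, where $G_x$ is the stabilizer in a chart. It is $\R^n$ only if $G_x$ is trivial. If it splits off $\R^{n-2}$, then $G_x$ is a subgroup of $\Or(2)$ without reflections. So $(i)$ implies $(ii)$.

The condition in the last assertion is clearly necessary. If it holds, take harmonic coordinates in a chart. The preimage of $S$ is closed and $\Ha^{n-1}$-null, hence removable for functions with bounded gradient. If $g\in C^{j+1,\alpha}$, the bounds on the covariant derivatives therefore give $\mathrm{Ric}\in C^{j,1}$. The elliptic equation for the Ricci tensor in harmonic coordinates \cite{DK} then gives $g\in C^{j+2,\alpha}$. By induction $g$ is smooth.
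\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:alex}]
The double $2X$ is an Alexandrov space without boundary \cite{Per}. If $X$ consists of orbifold points, then so does $2X$ by \cite[Proposition 1.3]{La}. The proof given there applies to our charts, since it only uses that their exponential maps are equivariant homeomorphisms and radial isometries near the origin.

Conversely, suppose that $2X$ satisfies the condition. By Theorem \ref{thm:main}, a small ball in $2X$ about a point of $\partial X$ is a quotient $M/G$ of a ball $M$ whose center is fixed by $G$. The preimage $\tilde R$ of the regular set $R$ is the complement of finitely many submanifolds of codimension at least two. So $\pi_1(\tilde R)<\pi_1(R)$ is normally generated by the $m$-th powers of the meridians around the strata of codimension two with angle $2\pi/m$. The natural involution of $2X$ preserves this subgroup. It therefore lifts to an isometry of $\tilde R$, and hence of $M$. This lift and $G$ generate a finite group whose quotient is a ball in $X$.
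\end{proof}

\section{Limits of Einstein manifolds}\label{sec:einstein}

Let $X$ be an Einstein limit of dimension $n\geq4$, with regular set $R$ and singular set $S$. Blow-ups of $X$ are again Einstein limits. The convergence to them is smooth on their regular sets, and limits of singular points are singular \cite{An90,CC}. A blow-up of the form $\R^j\times C(Z)$ is $\R^n$ unless $j\leq n-4$, and for $j=n-4$ the space $Z$ is a spherical space form \cite{CN}. In particular, $X$ has no boundary and satisfies the angle condition of Theorem \ref{thm:main}. We also use the following results of Jiang and Naber \cite{JN}. For $t\leq r\leq1$,
\begin{equation}\label{eq:mink}
\Ha^n\big(\{z\in B_r(y):d(z,S)\leq t\}\big)\leq Ct^4r^{n-4},
\end{equation}
where $C$ depends only on $n$, the Ricci bound and a lower volume bound. The measure $\Ha^{n-4}$ is locally finite on $S$, and at $\Ha^{n-4}$-almost every point of $S$ the tangent cone is unique and of the form $\R^{n-4}\times C(S^3/\Gamma)$.

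\subsection{Removable singularities}

The use of a refined Kato inequality in the following proof is taken from \cite{BKN}.

\begin{proof}[Proof of Theorem \ref{thm:removable}]
Clearly $(i)$ implies $(iii)$. The $\varepsilon$-regularity theorem for smooth Einstein metrics \cite{An89}, applied on the balls $B_{d(y,S)/2}(y)$, shows that $(iii)$ implies $(ii)$. Assume $(ii)$. It suffices to show that the curvature is bounded near $x$. Then Theorem \ref{thm:main} provides a chart, whose $W^{2,p}$ metric is Einstein almost everywhere and hence analytic in harmonic coordinates \cite{DK}.

Write $d_S=d(\cdot,S)$. After rescaling, we can assume that $(ii)$ holds on $B_{20}(x)\neq X$ and that the Einstein constant $\lambda$ satisfies $|\lambda|\leq\varepsilon$. Until further notice, constants depend only on $n$, on $\Theta(x)$ and on the exponents involved. The Weyl tensor $\mathcal W$ of an Einstein metric satisfies
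\[
|\Delta\mathcal W|\leq C(|\lambda|+|\mathcal W|)|\mathcal W|,\qquad |\nabla\mathcal W|^2\geq\tfrac{n+1}{n-1}\big|\nabla|\mathcal W|\big|^2,
\]
see \cite{BKN,CGH}. Put $a=(n-3)/(n-1)$ and $f=|\mathcal W|^a$. It follows that $\Delta f\geq-Vf$ weakly on $R$, with $V=C(|\lambda|+|\mathcal W|)$. On $B_1(x)\cap R$ we have
\[
f\leq Cd_S^{-2a},\qquad V\leq C\varepsilon d_S^{-2}.
\]

By \eqref{eq:mink}, $\int_{B_r(y)}d_S^{-q}\leq Cr^{n-q}$ for $0<q<4$. Summing over dyadic annuli about $y\in B_1(x)\cap R$ gives
\begin{equation}\label{eq:potential}
\int_{B_2(x)}\frac{d_S(z)^{-q}}{d(y,z)^{n-2}}\,dz\leq
\begin{cases}Cd_S(y)^{2-q}&\text{if }2<q<4,\\ C&\text{if }0<q<2.\end{cases}
\end{equation}
Near $x$ the measure is Ahlfors regular and supports a Poincar\'e inequality. So the Dirichlet Green function of $B_{10}(x)$ is comparable to $d(y,z)^{2-n}$ on $B_2(x)$, and subharmonic functions satisfy the mean value inequality \cite{BM}.

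Choose $\beta\in(2a,2)$, and let $b$ be the Green potential of the restriction of $d_S^{-2-\beta}$ to $B_2(x)$. It is finite and superharmonic on $B_1(x)\cap R$. Integrating over $B_{d_S(y)/2}(y)$ shows that $b\geq cd_S^{-\beta}$ there. For $\eta>0$ the function $(f-\eta b)_+$ therefore vanishes near $S$. It is a weak subsolution on the whole interior of $B_1(x)$, with right-hand side $-Vf$ restricted to its support. Subtract the Green potential of this bounded source, apply the mean value inequality and let $\eta\to0$. For $y\in R$ with $B_t(y)\subset B_1(x)$ we get
\begin{equation}\label{eq:mean}
f(y)\leq Ct^{-n}\int_{B_1(x)}f+C\int_{B_t(y)}\frac{V(z)f(z)}{d(y,z)^{n-2}}\,dz.
\end{equation}

For $\sigma>0$ let $A(t)$ be the supremum of $f/(d_S^{-a}+\sigma d_S^{-2a})$ on $B_t(x)\cap R$. It is finite for $t\leq1$. By \eqref{eq:mean} and \eqref{eq:potential},
\[
A(t)\leq C(t'-t)^{-n}+C_1\varepsilon A(t')\qquad\text{for }t<t'\leq1,
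\]
with constants independent of $\sigma$. Choose $\varepsilon$ so that $C_1\varepsilon\leq2^{-n-1}$. Iterating with the radii $1-2^{-j}$ gives $A(1/2)\leq C$. Letting $\sigma\to0$ we obtain $f\leq Cd_S^{-a}$ on $B_{1/2}(x)\cap R$, and thus $Vf\leq Cd_S^{-1-a}$. Since $1+a<2$, another application of \eqref{eq:mean} and \eqref{eq:potential} shows that $f$ is bounded on $B_{1/4}(x)\cap R$.
\end{proof}

\subsection{The dimension of the non-orbifold set}

Put $l=n-4\geq1$. Let $N\subset S$ be the closed set of points that are not orbifold points with an analytic Einstein chart. To prove Theorem \ref{thm:einstein}, suppose that $\dim N\geq l$. Remove from $N$ all its relatively open subsets of dimension less than $l$. By the sum theorem of dimension theory \cite{HW}, what remains is a nonempty closed set $A$ all of whose nonempty relatively open subsets have dimension at least $l$.

For $z\in A$, a \emph{$\delta$-flattening of $(z,r)$} is a continuous map $u:A\cap B_r(z)\to\R^l$ with $u(z)=0$ that changes distances by at most $\delta r$. By compactness there is $\delta_0\in(0,1/1000)$ such that any two $10\delta_0$-flattenings of $(z,r)$ agree up to an orthogonal map and an error of $r/4$.

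Fix a generic point $x$ of $A$. In every blow-up at $x$ with base points in $A$, the limits of points of $A$ are tips, and the tips form a Euclidean space of dimension at most $l$. Gromov--Hausdorff approximations into $\R^l$ can be made continuous by a partition of unity. So all pairs $(z,r)$ with $z$ near $x$ and $r$ small have $\delta_0$-flattenings. From now on we only consider such pairs.

We call $(z,r)$ \emph{essential} if the restriction of a $10\delta_0$-flattening to the set $\{y\in A:d(y,z)=r\}$ has no continuous extension $A\cap B_r(z)\to\R^l\setminus\{0\}$. By Borsuk's homotopy extension theorem, this does not depend on the flattening.

\begin{lem}\label{lem:essential}
No pair $(z,r)$ with $z$ near $x$ and $r$ small is essential.
\end{lem}
\begin{proof}
Suppose that $(z,r)$ is essential and let $u$ be a $\delta_0$-flattening. For $|w|\leq3r/4$, the map $u-w$ is homotopic to $u$ in $\R^l\setminus\{0\}$ on the distance sphere. So its restriction to this sphere has no extension without zeros either. In particular, the image of $u$ contains $B_{3r/4}(0)$.

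Now let $z'\in A\cap B_{r/2}(z)$ and $w=u(z')$. All zeros of $u-w$ lie in $B_{\delta_0r}(z')$, and $u-w$ restricts to a $10\delta_0$-flattening of $(z',r/10)$. If this pair were not essential, we could remove the zeros by changing $u-w$ inside $B_{r/10}(z')$. Hence it is essential, and by induction so is $(z',10^{-j}r)$ for all $j\geq1$.

Choose a generic point $x'$ of $A$ with $d(x',z)<r/2$. Let $y_i\in R$ converge to $x'$, let $z_i$ be a point of $A$ nearest to $y_i$, and put $r_i=d(y_i,z_i)$. Pass to a blow-up $Y=\R^j\times C(Z)$ along $(z_i,r_i)$. By Lemma \ref{lem:generic}, the limit $A_\infty$ of $A$ lies in $\R^j\times\{o\}$, and $j\leq l$. For each $T\geq1$ there are essential pairs $(z_i,t_i)$ with $Tr_i\leq t_i\leq10Tr_i$. They have $o(1)$-flattenings, and the images of these contain $B_{3t_i/4}(0)$. So $A_\infty$ contains arbitrarily large Euclidean $l$-balls centered at the base point. Therefore $j=l$ and $A_\infty=\R^l\times\{o\}$.

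It follows that $Z$ is a spherical space form and that $Y\setminus A_\infty$ is smooth and flat. The points $y_i$ subconverge to a point at distance $1$ from $A_\infty$, so
\[
d(y_i,S)^2|\Rm|(y_i)\leq r_i^2|\Rm|(y_i)\to0.
\]
By Theorem \ref{thm:removable} we have $x'\notin N$, a contradiction.
\end{proof}

We conclude by a projection argument of Federer--Fleming type.

\begin{proof}[Proof of Theorem \ref{thm:einstein}]
Let $Q$ be the intersection of $A$ with a small closed ball about $x$. Then $\Ha^l(Q)<\infty$ and $\dim Q\geq l$. By \cite[Chapter VI]{HW}, some continuous map $Q\to\R^l$ has a stable value. After approximating it, we obtain a Lipschitz map $f:X\to\R^l$ and a ball $B\subset\R^l$ such that every continuous map $Q\to\R^l$ sufficiently close to $f$ has $B$ in its image. We will construct such maps whose images have arbitrarily small measure. This contradiction proves the theorem.

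Let $\eta>0$ be small. Constants below may depend on $f$ and $Q$, but not on $\eta$. By the result of \cite{JN} on tangent cones, for $\Ha^l$-almost every $z\in Q$ and all small $r$ the pair $(z,2r)$ has a $(\delta_0\eta/100)$-flattening. For almost every $z\in Q$ there are also arbitrarily small $r$ with $\Ha^l(Q\cap B_r(z))\geq c(l)r^l$. By the Vitali theorem for Hausdorff measures (see \cite{AT} for both facts), there are finitely many disjoint balls $B_{r_\nu}(z_\nu)$ with both properties and with $r_\nu\leq\eta$ that cover $Q$ up to a set of measure at most $\eta$. In particular $\sum r_\nu^l\leq C$.

Let $B_r(z)$ be one of these balls and let $u$ be the flattening of $(z,2r)$. Tile $\R^l$ by cubes of side $\eta r$. For each center $w$ of a cube that belongs to $u(A\cap B_r(z))$ choose a preimage $z_w\in A\cap B_r(z)$. The balls $B_{\eta r/10}(z_w)$ are disjoint, each contains all preimages of its $w$, and $u-w$ is a $\delta_0$-flattening of $(z_w,\eta r/10)$. By Lemma \ref{lem:essential} we can change $u$ inside each of these balls so that it omits $w$. After a radial retraction, the new values lie in $B_{\eta r/5}(w)$. The new map omits all centers on $A\cap B_r(z)$. Projecting radially in each cube gives a continuous map $v$ from $A\cap B_r(z)$ to the $(l-1)$-skeleton of the tiling, with $|v-u|\leq C\eta r$.

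On a maximal $\eta r$-separated subset of $A\cap B_r(z)$ the map $u$ is $2$-bi-Lipschitz. Extending $f\circ u^{-1}$ from the image of this subset, we get a $C$-Lipschitz map $F:\R^l\to\R^l$ with $|F\circ u-f|\leq C\eta r$ on $A\cap B_r(z)$. Replace $f$ by $F\circ v$ on $Q\cap B_{(1-\eta)r}(z)$, and interpolate linearly between $F\circ v$ and $f$ on the rest of $Q\cap B_r(z)$. The image of the inner part lies in the image of the skeleton under $F$, which is a null set. The image of the rest lies in the $C\eta r$-neighborhood of $F(\partial B_r(0))$, which has measure at most $C\eta r^l$.

Doing this in all the balls gives a continuous map $f':Q\to\R^l$ with $|f'-f|\leq C\eta^2$ and
\[
\Ha^l(f'(Q))\leq C\eta+C\eta\sum_\nu r_\nu^l\leq C\eta.
\]
For small $\eta$ the image of $f'$ cannot contain $B$.
\end{proof}

This argument does not exclude that $N$ is a nowhere dense subset of positive measure in an $(n-4)$-dimensional disc, with the singularities partially smoothed in the gaps. So we leave the following open.

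\begin{qst}\label{qst:hausdorff}
Is the non-orbifold set of an Einstein limit $\Ha^{n-4}$-null, or even of Hausdorff dimension at most $n-5$?
\end{qst}

\end{document}
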